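# Conformal manifolds with no Poincaré–Einstein filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed manifold of dimension $n\ge 8$, the sphere included, carries a nonempty open set of conformal classes that are not the conformal infinity of any Poincaré–Einstein manifold, of any topology. Such classes occur in every path component of the space of classes with positive Yamabe constant. Null-cobordant examples with positive Yamabe constant exist in every dimension $n\ge3$. This answers a question of Gursky, Han and Stolz. The obstruction is local: for example, a sufficiently large geodesic ball in $\mathbb{HP}^2$ is never part of a conformal infinity.

## 1. Introduction

Let $n\geq3$. A *Poincaré–Einstein (PE) manifold* is the interior $X$ of a compact $(n+1)$-manifold with boundary $M$, with a metric $g$ such that $\mathrm{Ric}_g=-ng$ and $\rho^2g$ extends to a $C^2$ metric on $\overline X$ for a defining function $\rho$. The induced conformal class on $M$, which we assume smooth, is the *conformal infinity*. We do not assume that $X$ is orientable or spin, or that $M$ is connected.

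Call a conformal class on a closed manifold *unfillable* if it is not the conformal infinity of any PE manifold, and *positive* if its Yamabe constant is positive.

### Previous results

The problem of deciding which classes can be filled goes back to Fefferman and Graham [FG]. Graham and Lee [GL] filled all classes near the round one on $S^n$; see also [L2]. In his paper on the spectrum of PE manifolds, Lee [L1] remarked that no obstruction to filling was known.

For positive classes on $S^3$, Anderson [A2] developed a degree theory for existence on $B^4$. Building on Chang and Ge [CG], recent preprints of Loren [Lo] and of Mazurowski, Wang, Yao and Zhou [MWYZ] prove the Liouville theorem needed for this approach and construct equivariant fillings.

The known nonexistence results restrict the filling or impose pinching hypotheses (for the latter see [CGJQ]). Gursky and Han [GH] found positive classes on $S^{4k-1}$, $k\ge2$, with no filling on the ball. Gursky, Han and Stolz [GHS] extended this to any fixed spin manifold of dimension $4k\ge8$ whose boundary admits a positive class. Their index obstruction is constant on path components of positive classes, and it vanishes for a suitable choice of filling manifold. They asked whether every positive class on a null-cobordant manifold has *some* filling [GHS, §1]. To my knowledge, no unfillable class on a null-cobordant manifold was known, positive or not.

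### New results

**Theorem A.** *Let $(M,c)$ be a closed connected conformal manifold of dimension $n\ge8$, and let $B\subset M$ be open and nonempty. There is a class $c'$, equal to $c$ outside $B$, such that every class sufficiently $C^2$-close to $c'$ on $B$ is unfillable. If $c$ is positive, then $c'$ can be chosen so that it is joined to $c$ by a path of positive classes.*

On $S^8\subset\mathbb H^2\times\mathbb R$ there are explicit examples. Let $I_1,I_2,I_3$ be the standard complex structures on $\mathbb H^2$, and put $\eta_\alpha=\langle I_\alpha w,dw\rangle$ for $w\in\mathbb H^2$. The metrics
$$g_t=g_{S^8}-t(\eta_1^2+\eta_2^2+\eta_3^2),\qquad 0\le t<1,\tag{1.1}$$
all have scalar curvature at least $56$, and $[g_t]$ is unfillable for $t$ near $1$.

**Theorem B.**

1. *For every $n\ge3$, the product $\mathbb{RP}^2\times S^{n-2}(\ell)$ of round metrics is unfillable when the radius $\ell$ is large. It is positive and null-cobordant.*
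2. *$\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$ carries positive unfillable classes.*
3. *Every closed manifold of dimension $n\geq5$ whose universal cover is not spin carries unfillable classes.*

**Theorem C.** *For every $n\ge5$, a nonempty open set of conformal classes on $S^n$ has no filling on the ball $B^{n+1}$, nor on any stably parallelizable manifold.*

I do not know whether $S^n$ carries an unfillable class when $3\le n\le7$.

All three theorems follow from one local statement. Let $(N,h_N)$ be a closed connected Riemannian manifold, and let $K\subset N$ be a closed submanifold of codimension at least $4$, possibly empty. Let $k\ge0$ and $n=\dim N+k\ge3$. Put
$$Z=N\times\mathbb R^k,\qquad h=h_N+|da|^2,\qquad D_\varepsilon=\{(x,a)\in Z: d(x,K)\ge\varepsilon,\ |a|\le1/\varepsilon\}.$$
A conformal $n$-manifold $(M,c)$ *contains an $\varepsilon$-copy of $(N,K,k)$* if there are a metric $h'\in c$ and an embedding $\iota:D_\varepsilon\to M$ with $\|\iota^*h'-h\|_{C^2(D_\varepsilon)}<\varepsilon$. This is an open condition, and it places no restriction on the rest of $M$.

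**Theorem D.** *There is $\varepsilon=\varepsilon(N,h_N,K,k)>0$ with the following property. Suppose that the conformal infinity of a PE manifold $X$ contains an $\varepsilon$-copy of $(N,K,k)$. Then:*

1. *$X$ contains a submanifold $\Sigma$ diffeomorphic to $N$, with trivial normal bundle.*
2. *If $h_N$ has positive scalar curvature, then $\Sigma$ bounds a compact submanifold of $X$.*

The boundary need not contain a copy of $N$. The Einstein equation restores the missing set $K$ inside $X$.

### Method

Each point $p\in X$ determines a subsolution $u_p$ of the Yamabe equation on $M$ whose mass is at most that of one standard bubble. These functions were introduced by Dutta and Javaheri [DJ] and Li, Qing and Shi [LQS]. Chang and Ge [CG] used equality in the Sobolev inequality to force hyperbolicity. The distributional inequality for $u_p$ appears for $n=3$ in [Lo, MWYZ].

The new idea is to use the location and scale of $u_p$ as coordinates on $X$. Sets of codimension four are removable for subsolutions, so these coordinates extend over $K$. They are coarsely well defined because $u_p$ cannot concentrate in two distant places, a local relative of the Witten–Yau connectedness theorem [WY]. At small scales they form a chart. Positive scalar curvature bounds the scale from above, which makes a slice of $X$ a compact null-cobordism of $N$.

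**Notation.** Put
$$\kappa=\tfrac{n-2}2,\quad 2^*=\tfrac{2n}{n-2},\quad q=2^*-1,\quad c_n=\tfrac{n(n-2)}4,\quad \omega=\mathrm{vol}(S^n).$$
The conformal Laplacian is $L=-\Delta+\kappa J$, where $\Delta=\operatorname{div}\nabla$ and $J=\mathrm{scal}/(2n-2)$. A *subsolution* is a function $0\le u\in L^{2^*}$ with $Lu\le c_nu^q$ in the sense of distributions. Its *mass* is $\mathbf m(u)=\int u^{2^*}$. We write $V(R)$ for the volume of a ball of radius $R$ in hyperbolic $(n+1)$-space.

## 2. The functions $u_p$

In this section $X$ is a connected PE manifold and $h$ is any representative of its conformal infinity. By the boundary regularity theorem of [CDLS] and the Fefferman–Graham expansion, a neighborhood of infinity is a collar $(0,r_0]\times M$ on which
$$g=r^{-2}(dr^2+h_r),\qquad h_r=h-r^2P+o(r^2).$$
Here $P$ is the Schouten tensor of $h$, so $\operatorname{tr}P=J$. The expansion may be differentiated along $M$ and by $r\partial_r$.

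**Proposition 2.1.** *There are positive Lipschitz functions $u_p$ on $M$, for $p\in X$, with the following properties.*

**(a)** *$u_{p'}\le e^{\kappa d(p,p')}u_p$. Given $p$, $\xi\in M$ and $T>0$, there is $p'$ with $d(p,p')=T$ and $u_{p'}(\xi)=e^{\kappa T}u_p(\xi)$.*

**(b)** *Each $u_p$ is a subsolution.*

**(c)** *$\mathbf m(u_p)\le\omega\,\mathrm{vol}B(p,R)/V(R)\le\omega$ for all $R>0$.*

**(d)** *Let $s=d(p,p')>0$ and $\eta>0$. If $u_{p'}\le e^{\kappa(s-2\eta)}u_p$ on a Borel set $E$, then*
$$\int_Eu_p^{2^*}\le\omega-\big|\{v\in T_pX:\ |v|=1,\ d(\exp_p(sv),p')<\eta\}\big|.$$

**(e)** *As $p\to\xi\in M$, $u_p\to0$ locally uniformly on $M\setminus\{\xi\}$. If $p=(r,\xi)$ with $r$ small, then $u_p\ge(2e^{-2}/r)^{\kappa}$ on $B_h(\xi,r)$.*

*Proof.* Put $t=-\log r$. The level sets of $t$ have second fundamental form
$$\mathrm{II}=r^{-2}\big(h_r-\tfrac r2\partial_rh_r\big)=r^{-2}\big(h_r+r^2P+o(r^2)\big).$$
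Fix $p$, and shrink the collar so that it misses $p$ and $\mathrm{II}>0$. A unit speed geodesic from $p$ enters the collar with $\dot t\ge0$, and there it satisfies
$$\ddot t=(1+O(e^{-2t}))(1-\dot t^2).$$
It therefore stays in the collar with $\dot t>0$. Unless $\dot t\equiv1$, we have $\frac d{dt}\log(1-\dot t^2)=-2+O(e^{-2t})$. In either case $1-\dot t^2\le Cr^2$.

By the first variation formula, the functions
$$f_r(\xi)=d(p,(r,\xi))+\log r$$
are thus uniformly Lipschitz on $(M,h)$. They decrease as $r\downarrow0$ and are bounded below, so they converge uniformly to a Lipschitz function $b_p$. Define
$$u_p=(2e^{-b_p})^\kappa .$$

(a) The inequality is the triangle inequality. For the second assertion, take the point at distance $T$ from $p$ on a minimizing geodesic to $(r,\xi)$, and pass to a limit as $r\to0$.

(b) Suppose that $\phi$ is $C^2$ and $b_p-\phi$ has a strict local minimum at $\xi_0$. Then $f_r-\phi$ has local minima at points $\xi_r\to\xi_0$. Let $p_r$ be the point at distance $r$ from $p$ on a minimizing geodesic to $x_r=(r,\xi_r)$. The function $\tilde d=r+d(p_r,\cdot)$ is smooth near $x_r$ and touches $d(p,\cdot)$ from above there. Laplace comparison gives
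$$\Delta_g\tilde d(x_r)\le n\coth d(p_r,x_r)=n+2nr^2e^{-2b_p(\xi_0)}+o(r^2).\tag{2.1}$$

Let $\mathcal T$ be the tangent space at $x_r$ to the level set of $r$. At $x_r$ we have
$$d\tilde d|_{\mathcal T}=d\phi,\qquad \partial_t\tilde d=(1-r^2|d\phi|_{h_r}^2)^{1/2},\qquad \nabla^2\tilde d|_{\mathcal T}\ge\nabla^2_{h_r}\phi+(\partial_t\tilde d)\,\mathrm{II}.$$
Since $\nabla^2\tilde d(\nabla\tilde d,\cdot)=0$, orthogonal projection of $\mathcal T$ onto $(\nabla\tilde d)^\perp$ preserves the Hessian. It pulls $g$ back to $\gamma=r^{-2}h_r-d\phi^2$. Hence
$$\Delta_g\tilde d=\operatorname{tr}_\gamma(\nabla^2\tilde d|_{\mathcal T})\ge r^2\Delta_h\phi+\big(1-\tfrac{r^2}2|d\phi|^2\big)\big(n+r^2J+r^2|d\phi|^2\big)+o(r^2).$$
Comparing with (2.1), we obtain
$$\Delta_h\phi-\kappa|d\phi|^2+J\le2ne^{-2b_p}\quad\text{at }\xi_0 .$$

This says that $-\Delta u_p\le c_nu_p^q-\kappa Ju_p$ in the viscosity sense. The right side is Lipschitz, so locally it equals $-\Delta w$ with $w\in C^2$. Then $u_p-w$ is subharmonic, and the inequality holds in distributions.

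(c) A point $(r,\xi)$ lies in $B(p,R)$ exactly when $r>e^{f_r(\xi)-R}$. Also $V(R)\sim\omega e^{nR}/(n2^n)$. The uniform convergence of $f_r$ therefore gives, for every Borel set $E$ and every small $r_1$,
$$\lim_{R\to\infty}\frac{\mathrm{vol}\big(B(p,R)\cap((0,r_1)\times E)\big)}{V(R)}=\frac1\omega\int_Eu_p^{2^*}.\tag{2.2}$$
Take $E=M$ and apply the Bishop–Gromov inequality.

(d) If $r_1$ is small, every $x\in(0,r_1)\times E$ satisfies $d(p,x)>s$ and $d(p,x)-d(p',x)<s-\eta$. Let $v$ be the initial vector of a minimizing geodesic from $p$ to $x$. Then
$$d(p,x)\ge s+d(p',x)-d(\exp_p(sv),p'),$$
so $d(\exp_p(sv),p')>\eta$. Now use (2.2) and Bishop's bound on the Jacobian of $\exp_p$.

(e) Fix a collar on which $h/4\le h_r\le4h$. Let $p=(r,\xi)$ and $d_h(\xi,\xi')\ge\sigma$. The map
$$(r',\zeta)\mapsto\big(r',\tfrac12\min\{d_h(\xi,\zeta),\sigma\}\big)$$
from the collar to the hyperbolic half-plane does not increase lengths. So a path in the collar from $p$ to $(r',\xi')$ has length at least $\log(\sigma^2/(8rr'))$. A path that leaves the collar has length at least $\log(r_0^2/(rr'))$. Thus $b_p(\xi')\ge-\log r-C_\sigma$, which proves the first assertion.

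A horizontal path followed by a vertical one gives $b_p(\xi')\le\log r+2d_h(\xi,\xi')/r$, which proves the second. ∎

## 3. Subsolutions

**Lemma 3.1.** *Let $\Gamma$ be a closed submanifold of codimension at least $4$, possibly empty, in a Riemannian $n$-manifold $(Z',h')$. Let $u_i$ be locally Lipschitz subsolutions of mass at most $\omega$ for metrics $h_i$. Suppose that their domains eventually contain each compact subset of $Z'\setminus\Gamma$, and that $h_i\to h'$ in $C^2_{\rm loc}(Z'\setminus\Gamma)$. Then a subsequence converges almost everywhere to a subsolution on all of $Z'$, of mass at most $\omega$.*

*Proof.* Testing the inequality against $\chi^2u_i$, for cutoff functions $\chi$, bounds $u_i$ in $H^1_{\rm loc}(Z'\setminus\Gamma)$. A subsequence converges almost everywhere and in $L^q_{\rm loc}$ to a subsolution $u$ on $Z'\setminus\Gamma$. Fatou's lemma bounds its mass.

Let $0\le\phi\in C_c^\infty(Z')$. Let $\chi_\sigma$ be a standard cutoff, equal to $0$ within distance $\sigma$ of $\Gamma$ and to $1$ beyond distance $2\sigma$. On the support of $\phi$,
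$$\big\||\nabla\chi_\sigma|+|\nabla^2\chi_\sigma|\big\|_{L^{2n/(n+2)}}\le C\sigma^{-2}\sigma^{4(n+2)/(2n)}=C\sigma^{4/n}.$$
Test against $\chi_\sigma\phi$ and let $\sigma\to0$. The error terms vanish by Hölder's inequality, since $u\in L^{2^*}$. ∎

On $\mathbb R^n$ or on $Z=N\times\mathbb R^k$, for $y=(\lambda,z)$ with $\lambda>0$, define
$$U_y=\left(\frac{2\lambda}{\lambda^2+d(z,\cdot)^2}\right)^{\kappa},\qquad A(u,y)=\frac1\omega\int u\,U_y^q .$$
Balls of radius $s$ in these spaces have volume at most $Cs^n$. Hence
$$\int U_y^{2^*}\le C,\qquad\int_{d(z,\cdot)>R\lambda}U_y^{2^*}\le CR^{-n},\qquad\int U_y^q\le C\lambda^\kappa.\tag{3.1}$$

In the Euclidean case we regard $y$ as a point of the hyperbolic half-space $\mathbf H=(0,\infty)\times\mathbb R^n$. Then $\mathbf m(U_y)=\omega$. By Hölder's inequality, $A(U_y,y')\le1$, with equality only for $y'=y$. Up to a term independent of $y$, the quantity $-\kappa^{-1}\log U_y(\zeta)$ is the Busemann function of $\zeta$. Therefore
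$$\sup_{\mathbb R^n}\,U_{y'}/U_y=e^{\kappa d_{\mathbf H}(y,y')}.\tag{3.2}$$

**Lemma 3.2.**

1. *A nonzero subsolution on $\mathbb R^n$ of mass at most $\omega$ equals $U_y$ for some $y\in\mathbf H$.*
2. *If $h_N$ has positive scalar curvature, there are $\tau_1,m_0>0$ such that every nonzero subsolution $u$ on $Z$ satisfies $\mathbf m(u)\ge m_0$, and $A(u,y)>\tau_1$ for some $y\in(0,1)\times Z$.*

*Proof.* Since $u^q\in L^{2n/(n+2)}$, we can solve $Lv=c_nu^q$ with $v\in\dot H^1(\mathbb R^n)$ or $v\in H^1(Z)$, respectively. By Kato's inequality, $w=(u-v)_+\in L^{2^*}$ satisfies $\Delta w\ge\kappa Jw\ge0$. It tends to zero at infinity by the mean value inequality, and so vanishes by the maximum principle. Thus $u\le v$.

(1) The sharp Sobolev inequality gives
$$c_n\omega^{2/n}\|v\|_{2^*}^2\le\int|\nabla v|^2=c_n\int u^qv\le c_n\mathbf m(u)^{2/n}\|u\|_{2^*}\|v\|_{2^*}\le c_n\omega^{2/n}\|v\|_{2^*}^2 .$$
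So $u=v$ is a Sobolev extremal of mass $\omega$. By the Aubin–Talenti classification it is some $U_y$.

(2) We have $Lv=Qv$ with $0\le Q\le c_nv^{q-1}\in L^{n/2}$. By the Brezis–Kato theorem [BK], an $H^1$ solution of such an equation is locally in every $L^s$ with $s<\infty$. The bounds are uniform over unit balls, because $Z$ has bounded geometry and $Q^{n/2}$ is integrable. Since $Lv\le c_nv^q$, elliptic estimates then show that $v$ is bounded.

Put $\Lambda=\|u\|_\infty$. The maximum principle gives
$$\Lambda\le\sup v\le c_n\Lambda^q/(\kappa\min J),$$
so $\Lambda\ge c(Z)>0$. Since $\Delta u\ge-c_n\Lambda^q$, the mean value inequality gives
$$u(z)\le C\lambda^{-n}\int_{B(z,\lambda)}u+C\lambda^2\Lambda^q$$
for almost every $z$ and all $\lambda<1$.

Choose $z$ with $u(z)\ge\Lambda/2$, and take $\lambda=\theta\Lambda^{-1/\kappa}$ with $\theta=\theta(Z)$ small. Then $\lambda<1$ and $\lambda^2\Lambda^q=\theta^2\Lambda$, so $\int_{B(z,\lambda)}u\ge c\lambda^{n-\kappa}$. On this ball $U_{(\lambda,z)}^q\ge\lambda^{\kappa-n}$. This gives $\tau_1$. Hölder's inequality and (3.1) then give $m_0$. ∎

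## 4. Location and scale

We begin the proof of Theorem D. Let $\varepsilon_i\to0$, and let $X_i$ be PE manifolds whose conformal infinities $(M_i,[h_i])$ contain $\varepsilon_i$-copies of $(N,K,k)$. It suffices to prove the conclusions for large $i$.

Identify $D_i=D_{\varepsilon_i}$ with its image, so that $\|h_i-h\|_{C^2(D_i)}<\varepsilon_i$. Since $D_i$ is connected for large $i$, we may assume that $X_i$ is connected. For $p\in X_i$, restrict $u_p$ to $D_i$, extend it by zero to $Z$, and write $A(p,y)=A(u_p,y)$. The volume forms of $h_i$ and $h$ differ on $D_i$ by a factor $1+o(1)$.

Give $Y=(0,\infty)\times Z$ the metric $\lambda^{-2}(d\lambda^2+h)$, and write its points as $(\lambda,z)=(\lambda,x,a)$. Put $\delta_i=\varepsilon_i^{1/4}$. Let $\Lambda_i=1$ if $h_N$ has positive scalar curvature, and $\Lambda_i=\delta_i^{1/4}$ otherwise. Define
$$\begin{aligned}Y_i&=\{\lambda+d(x,K)\ge\delta_i^3,\ \ |a|\le\delta_i^{-2},\ \ \lambda\le\Lambda_i\},\\ Y_i^\circ&=\{\lambda+d(x,K)\ge\delta_i^2,\ \ |a|\le\delta_i^{-1},\ \ \lambda\le\Lambda_i^2\}.\end{aligned}$$
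Along a path of bounded length in $Y$, $\lambda$ changes by a bounded factor and $z$ moves by $O(\lambda)$. Consequently, for $y_i=(\lambda_i,z_i)$,
$$\text{if } d_Y(y_i,Y_i^\circ)\text{ is bounded and }\lambda_i\le1,\text{ then }y_i\in Y_i\text{ for large }i.\tag{4.1}$$

### Profiles

After passing to a subsequence, any sequence $y_i=(\lambda_i,x_i,a_i)\in Y_i$ is of one of two types.

* **Small type: $\lambda_i\to0$.** Use the charts $\zeta\mapsto\exp_{z_i}(\lambda_i\zeta)$ for $\zeta\in\mathbb R^n$. Multiply metrics by $\lambda_i^{-2}$ and functions by $\lambda_i^\kappa$; this preserves subsolutions and their masses. Since $\varepsilon_i\ll\lambda_i+d(x_i,K)$, the complement of $D_i$ either leaves every compact set or shrinks to an affine subspace of codimension at least $4$. Rescaling $\lambda$ as well gives charts in which $(Y,y_i)$ converges to $(\mathbf H,(1,0))$.

* **Large type: $\lambda_i$ has a positive limit.** This occurs only when $h_N$ has positive scalar curvature. Use translation by $-a_i$ as the chart. The translates of $D_i$ exhaust $Z\setminus(K\times\mathbb R^k)$.

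Let $p_i\in X_i$ be arbitrary. By Lemma 3.1, a subsequence of $u_{p_i}$ converges almost everywhere in these charts to a subsolution $u$ of mass at most $\omega$, defined on all of $\mathbb R^n$ or all of $Z$. We call $u$ a *profile of $(p_i)$ along $(y_i)$*. The convergence is also locally weak in $L^{2^*}$. By the tail bound in (3.1),
$$A(p_i,y_i')\to A(u,y')\quad\text{whenever }y_i'\to y'\text{ in the charts.}\tag{4.2}$$

**Lemma 4.1.** *For every $\tau>0$ there is $C$ such that the following holds for large $i$. If $p\in X_i$ and $y,y'\in Y_i$ satisfy $A(p,y)\ge\tau$ and $A(p,y')\ge\tau$, then $d_Y(y,y')\le C$.*

*Proof.* Otherwise, along a subsequence, there are such $p_i,y_i,y_i'$ with $d_Y(y_i,y_i')\to\infty$. By (4.2), the profiles $u,u'$ of $(p_i)$ along $(y_i)$ and $(y_i')$ are nonzero.

After passing to a subsequence and possibly exchanging $y_i$ and $y_i'$, either $\lambda_i'/\lambda_i\to0$ or $d(z_i,z_i')/(\lambda_i+\lambda_i')\to\infty$. In both cases, for fixed $R$, the balls $B(z_i,R\lambda_i)$ and $B(z_i',R\lambda_i')$ meet in a set of volume $o(\lambda_i^n)$. Fatou's lemma gives
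$$\mathbf m(u)+\mathbf m(u')\le\omega.$$
A nonzero profile of small type has mass $\omega$, by Lemma 3.2(1). So both sequences are of large type, and $|a_i-a_i'|\to\infty$.

We now move $p_i$ towards the boundary. Choose $\xi\notin K\times\mathbb R^k$ at which the translates of $u_{p_i}$ converge to $u(\xi)>0$. Let $\xi_i$ be the translate of $\xi$ by $a_i$, and fix $\sigma>0$ with $B(\xi_i,2\sigma)\subset D_i$ for large $i$. For $T\in\mathbb N$, Proposition 2.1(a) gives $p_i^T$ with
$$u_{p_i^T}(\xi_i)=e^{\kappa T}u_{p_i}(\xi_i),\qquad u_{p_i^T}\ge e^{-\kappa T}u_{p_i}.$$
For fixed $T$, every profile of $(p_i^T)$ along $(y_i')$ is nonzero. By Lemma 3.2(2) its mass is at least $m_0$, which is independent of $T$. We may therefore choose $i=i(T)\to\infty$ so that $w_T=u_{p_i^T}$ satisfies
$$w_T(\xi_i)\to\infty,\qquad\int_{B(\xi_i,\sigma)}w_T^{2^*}\le\omega-m_0/2 .$$

Let $\zeta_T$ maximize $(\sigma-d(\xi_i,\cdot))^\kappa w_T$ on $B(\xi_i,\sigma)$, and rescale about $\zeta_T$ at the scale $w_T(\zeta_T)^{-1/\kappa}$. The rescaled functions equal $1$ at the origin and are at most $2^\kappa$ on balls whose radii tend to infinity. Their Laplacians are bounded below, so the mean value inequality bounds their integrals over the unit ball away from zero. A subsequence converges to a nonzero subsolution on $\mathbb R^n$ of mass at most $\omega-m_0/2$. This contradicts Lemma 3.2(1). ∎

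### The map $F_i$

By Proposition 2.1(e), there is $\tau_0\in(0,1)$, independent of $i$, such that
$$A(p,(r,\xi))\ge\tau_0\quad\text{for the collar point }p=(r,\xi).\tag{4.3}$$
This holds for $\xi$ in any compact subset of the interior of $D_i$, once $r$ is small enough depending on that subset and on $i$. In the case of positive scalar curvature we also require $\tau_0\le\tau_1$. Define
$$\Omega_i=\{p\in X_i:\ \sup_{Y_i}A(p,\cdot)\ge\tau_0\}.$$

This set is closed, by Proposition 2.1(a). For $p\in\Omega_i$ the supremum is attained, because $A(p,y)\le C\lambda^\kappa\sup u_p$ by (3.1). Let
$$F_i:\Omega_i\to Y_i$$
be a Borel choice of maximizer, for instance the lexicographically least one after embedding $Y$ in a Euclidean space. It need not be continuous.

**Lemma 4.2.** *Let $p_i\in\Omega_i$, and suppose that $y_i=F_i(p_i)$ stays at bounded distance from $Y_i^\circ$.*

1. *For each $R$, we have $B(p_i,R)\subset\Omega_i$ for large $i$, and $d_Y(F_i(\cdot),y_i)$ is bounded on $B(p_i,R)$ independently of $i$.*
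2. *If $\lambda_i\to0$, then along a subsequence $(X_i,p_i)$ converges smoothly to a hyperbolic space $X_\infty$. In the charts at $y_i$, the maps $F_i$ converge locally uniformly to an isometry $\Phi:X_\infty\to\mathbf H$.*

*Proof.* (1) Let $p_i'\in B(p_i,R)$ be any sequence. Then $A(p_i',y_i)\ge e^{-\kappa R}\tau_0$, so every profile $u'$ of $(p_i')$ along $(y_i)$ is nonzero. By Lemma 3.2, $A(u',y')>\tau_0$ for some $y'$ in $\mathbf H$ or in $(0,1)\times Z$. The points corresponding to $y'$ in the charts lie in $Y_i$, by (4.1). Hence $p_i'\in\Omega_i$ for large $i$, by (4.2). Lemma 4.1, with $\tau=e^{-\kappa R}\tau_0$, bounds $d_Y(F_i(p_i'),y_i)$.

(2) Each profile $u'$ above now has mass $\omega$. By Proposition 2.1(c),
$$\mathrm{vol}B(p',s)/V(s)\to1$$
uniformly for $p'\in B(p_i,R)$ and $s>0$.

Anderson's theorem [A1, §3] gives a lower bound for the harmonic radius where the Ricci curvature is bounded and all small balls have almost Euclidean volume. For Einstein metrics this implies smooth subconvergence. Thus $(X_i,p_i)$ subconverges smoothly to a complete Einstein manifold $X_\infty$. Equality holds there in the Bishop–Gromov inequality, so $X_\infty$ is hyperbolic space.

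Take a diagonal subsequence over a countable dense subset of $X_\infty$, and use Proposition 2.1(a). We obtain a map $\Phi:X_\infty\to\mathbf H$ such that every sequence $p_i'\to p'\in X_\infty$ has profile $U_{\Phi(p')}$.

By part (1), $F_i(p_i')$ is bounded in the charts. By maximality, (4.1) and (4.2), each of its limit points $y'$ satisfies $A(U_{\Phi(p')},y')\ge1$. Hence $y'=\Phi(p')$. This proves that $F_i\to\Phi$ locally uniformly.

By Proposition 2.1(a) and (3.2), $\Phi$ is $1$-Lipschitz. Suppose that
$$d(\Phi(p'),\Phi(p''))\le d(p',p'')-3\eta$$
for some $p',p''$ and $\eta>0$. Choose $p_i'\to p'$ and $p_i''\to p''$, and put
$$E_i=\{u_{p_i''}\le e^{\kappa(d(p_i',p_i'')-2\eta)}u_{p_i'}\}\subset M_i .$$
By (3.2), almost every point of $\mathbb R^n$ lies, in the charts, in $E_i$ for large $i$. Fatou's lemma gives $\liminf\int_{E_i}u_{p_i'}^{2^*}\ge\omega$. But by smooth convergence, the set of directions in Proposition 2.1(d) has measure bounded away from zero. This is a contradiction.

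So $\Phi$ preserves distances. It is therefore an isometry onto $\mathbf H$. ∎

**Lemma 4.3.** *Fix $i$, and let $p_j\in\Omega_i$.*

1. *If $F_i(p_j)$ stays in a compact subset of $Y$, then $p_j$ stays in a compact subset of $X_i$.*
2. *If $F_i(p_j)\to(0,\xi)$ with $\xi$ in the interior of $D_i$, then $p_j\to\xi$ in $\overline{X_i}$.*

*Proof.* (1) If a subsequence tends to a boundary point, then $u_{p_j}\to0$ weakly in $L^{2^*}$, by Proposition 2.1(c) and (e). The functions $U^q_{F_i(p_j)}$ form a precompact subset of the dual space. This contradicts $A(p_j,F_i(p_j))\ge\tau_0$.

(2) If a subsequence converges to a point of $\overline{X_i}$ other than $\xi$, then $u_{p_j}$ is uniformly bounded near $\xi$, by Proposition 2.1(a) or (e). Then (3.1) gives $A(p_j,F_i(p_j))\to0$, which is again a contradiction. ∎

## 5. Proof of Theorem D

Constants in this section are independent of $i$.

### Step 1. Smoothing

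Let $Q_i=F_i^{-1}(Y_i^\circ)$, and let $O_i\subset X_i$ be its open neighborhood of radius $1$. Embed $N$ in some $\mathbb R^l$, with nearest point projection $\Pi$. Fix a smooth function $\psi\ge0$ on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1)$. Wherever the formulas make sense, put
$$(\bar\lambda,\bar x,\bar a)(p)=\frac{\int F_i(p')\,\psi(d(p,p'))\,dp'}{\int\psi(d(p,p'))\,dp'},\qquad G_i=(\bar\lambda,\Pi(\bar x),\bar a).$$

By Lemma 4.2(1), for large $i$ the averages are defined and continuous on $O_i$. Writing $F_i=(\lambda,x,a)$, the same lemma gives
$$C^{-1}\lambda\le\bar\lambda\le C\lambda,\qquad|\bar x-x|+|\bar a-a|\le C\lambda\qquad\text{on }O_i.\tag{5.1}$$
In particular, $G_i$ is defined on the open set $O_i'=\{p\in O_i:\bar\lambda(p)<2\delta_i\}$.

**Claim.** *There is $C_0$ such that for every $R$ there is $R'\ge R$ with the following property. For large $i$ and every $p\in O_i'$, the map $G_i$ is a smooth embedding of $B(p,R')$, its image contains $B_Y(G_i(p),R)$, and $d_Y(G_i,F_i)\le C_0$ on $B(p,R')$.*

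To prove this, take any sequence $p_i\in O_i'$. Lemma 4.2(2) applies to it. The kernels $\psi(d(\cdot,\cdot))$ converge smoothly, because $X_\infty$ has infinite injectivity radius. The rescaled embeddings of $N$ and the rescaled projections $\Pi$ converge smoothly to linear maps. Derivatives of the averages fall on the kernels. So, in the charts at $F_i(p_i)$, the maps $G_i$ converge in $C^1_{\rm loc}$ to the corresponding Euclidean average of $\Phi$.

By the translation, rotation and dilation symmetries of $\mathbf H$, this average is $\Phi$ followed by $(\lambda,\zeta)\mapsto(c\lambda,\zeta)$, where $c=c(n,\psi)>0$. That is a bi-Lipschitz diffeomorphism at distance $|\log c|$ from $\Phi$. The claim follows, since a sequence of counterexamples would have a subsequence with this limit.

### Step 2. The copy of $N$

Fix $\xi_0=(x_0,0)\in Z$ with $x_0\notin K$. Consider the connected set
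$$T_i=\big(\{\delta_i\}\times N\times\{0\}\big)\cup\big((0,\delta_i]\times\{\xi_0\}\big)\subset Y .$$
A neighborhood of $T_i$ of any fixed radius lies in $Y_i^\circ$ for large $i$. Put $\widetilde T_i=O_i'\cap G_i^{-1}(T_i)$. By the claim, $G_i:\widetilde T_i\to T_i$ is a local homeomorphism, and $\widetilde T_i\subset Q_i$.

This map is also proper. Indeed, suppose that $p_j\in\widetilde T_i$ and $G_i(p_j)$ converges in $T_i$. By Lemma 4.3(1), a subsequence of $p_j$ converges to a point of $\overline{Q_i}\subset O_i$. By continuity this point lies in $\widetilde T_i$.

It follows that all fibers have the same finite cardinality. We show that this cardinality is one by examining the fiber over $(r,\xi_0)$. Here $i$ is large and fixed, and $r\to0$.

Near $\xi_0$, the collar coordinates of $X_i$ identify it with a subset of $Y$, and the two metrics agree within a factor of $4$. By (4.3) and Lemma 4.1, every collar point $p=(r',\xi)$ close enough to $\xi_0$ lies in $\Omega_i$ and satisfies $d_Y(F_i(p),(r',\xi))\le C$. So $p\in O_i'$, and
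$$d_Y\big(G_i(p),(r',\xi)\big)\le C_1,\tag{5.2}$$
with $C_1$ independent of $i$. We take $i$ large enough for the claim to hold with $R=10C_1$.

*The fiber is nonempty.* Apply (5.2) and the claim at $p=(r,\xi_0)$. We obtain $p'$ with $G_i(p')=(r,\xi_0)$ and $d_Y(F_i(p'),T_i)\le C_0$. Thus $p'\in Q_i$, and so $p'\in\widetilde T_i$.

*The fiber has at most one point.* By Lemma 4.3(2), all its points approach $\xi_0$ as $r\to0$. By (5.2), their collar coordinates then lie within $C_1$ of $(r,\xi_0)$ in $Y$. Any two of them are therefore at distance less than $10C_1$ in $X_i$. By the injectivity in the claim they coincide.

Consequently
$$\Sigma=\{p\in O_i:\ \bar\lambda(p)=\delta_i,\ \bar a(p)=0\}$$
is mapped diffeomorphically onto $\{\delta_i\}\times N\times\{0\}$ by $G_i$. It is a regular level set, so its normal bundle is trivial. This proves part (1).

### Step 3. The null-cobordism

Suppose that $h_N$ has positive scalar curvature, so that $\Lambda_i=1$. The map $(\bar\lambda,\bar a)$ is continuous on $O_i$ and is a smooth submersion on $O_i'$. By relative smoothing and transversality, there is a smooth map $(f_0,f):O_i\to\mathbb R\times\mathbb R^k$ such that:

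* it is within $\delta_i/4$ of $(\bar\lambda,\bar a)$;
* it equals $(\bar\lambda,\bar a)$ where $\bar\lambda\le3\delta_i/2$;
* $0$ is a regular value of $f$.

Then
$$W=\{p\in O_i:\ f_0(p)\ge\delta_i,\ f(p)=0\}$$
is a smooth manifold with boundary $\Sigma$.

By (5.1), $F_i(W)$ lies in
$$\{\delta_i/(2C)\le\lambda\le1,\ |a|\le C+1\}.$$
Because $\Lambda_i=1$, this is a compact subset of $Y_i^\circ$ for large $i$. Hence $W\subset Q_i$, and $W$ is relatively compact in $X_i$ by Lemma 4.3(1). Its closure lies in $\overline{Q_i}\subset O_i$, and $W$ is closed in $O_i$. So $W$ is compact. This proves part (2). ∎

## 6. Applications

The planes $\mathbb{RP}^2$, $\mathbb{CP}^2$ and $\mathbb{HP}^2$ have positive scalar curvature. Their Euler characteristics are odd, so they do not bound compact manifolds. By Theorem D, if $N$ is one of them and $\varepsilon$ is small, **every conformal class containing an $\varepsilon$-copy of $(N,K,k)$ is unfillable.**

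### Proof of Theorem B

(1) For large $\ell$, the product contains an $\varepsilon$-copy of $(\mathbb{RP}^2,\emptyset,n-2)$. It has positive scalar curvature and bounds $\mathbb{RP}^2\times B^{n-1}$.

(2) The Gromov–Lawson connected sum [GrL] preserves positive scalar curvature and changes the metrics only in arbitrarily small balls. It can therefore be arranged to contain an $\varepsilon$-copy of $(\mathbb{CP}^2,\mathrm{pt},0)$.

(3) The class $w_2$ is nonzero on some element of $\pi_2(M)$. Since $n\ge5$, this element is represented by an embedded sphere. Its normal bundle is the unique nontrivial bundle of rank $n-2$ over $S^2$, whose total space is $(\mathbb{CP}^2\setminus\mathrm{pt})\times\mathbb R^{n-4}$. So the domain $D_\varepsilon$ of $(\mathbb{CP}^2,\mathrm{pt},n-4)$ embeds in $M$. Extend its metric arbitrarily. ∎

### Proof of Theorem C

Let $N$ be a K3 surface with any metric, let $K$ be a point, and let $k=n-4\ge1$. The complement $N_0$ of a small ball in $N$ is obtained from $B^4$ by attaching $22$ two-handles with even framings [GS]. Links of circles in $S^4$ are trivial, and their framings are determined by parity. So $N_0\times[-1,1]$ is a boundary connected sum of copies of $S^2\times B^3$, and it embeds in $\mathbb R^5$.

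Hence $D_\varepsilon$ embeds in $S^n$, and a nonempty open set of classes on $S^n$ contains an $\varepsilon$-copy of $(N,K,k)$. By Theorem D(1), any filling of such a class contains $N$ with trivial normal bundle. Since $p_1(N)\ne0$, the filling is not stably parallelizable. ∎

### The metrics (1.1)

Let $g_{S^7}=g_H+g_V$ be the horizontal–vertical splitting for the Hopf fibration $S^7\to S^4$. In polar coordinates on $S^8$,
$$g_t=d\theta^2+\sin^2\theta\,\big(g_H+(1-t\sin^2\theta)g_V\big).$$
For $t=1$ and $\theta<\pi/2$, this is the standard metric of $\mathbb{HP}^2$ in polar coordinates about a point. The cut locus of that point is $\mathbb{HP}^1$, which has codimension $4$. So $[g_t]$ contains an $\varepsilon$-copy of $(\mathbb{HP}^2,\mathbb{HP}^1,0)$, and is unfillable, for $t$ near $1$.

The scalar curvature of $d\theta^2+a^2g_H+b^2g_V$ is
$$\frac{48}{a^2}+\frac6{b^2}-\frac{12b^2}{a^4}-8\frac{a''}a-6\frac{b''}b-12\frac{a'^2}{a^2}-6\frac{b'^2}{b^2}-24\frac{a'b'}{ab}.$$
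Substituting $a=\sin\theta$ and $b=\sin\theta\sqrt{1-t\sin^2\theta}$ gives
$$\mathrm{scal}(g_t)=56+12t+\frac{60\,t\cos^2\theta}{1-t\sin^2\theta}\ge56 .\tag{6.1}$$

### Proof of Theorem A

Write $\mathcal E_h(\phi)=\int|\nabla\phi|^2+\kappa J\phi^2$. A class $[h]$ on a closed manifold is positive exactly when $\mathcal E_h(\phi)\ge c_0\|\phi\|_{2^*}^2$ for some $c_0>0$, or equivalently when $L_h$ has positive first eigenvalue. Hölder's inequality gives the following stability property.

**(S)** *Suppose that $\mathcal E_h(\phi)\ge c_0\|\phi\|_{2^*}^2$ for all $\phi$ supported in some domain, and that $\|J\|_{n/2}\le C$ there. Then the inequality persists, with constant $c_0/2$, under changes of metric that are small in $C^0$ and change $J$ by a small amount in $L^{n/2}$. The required smallness depends only on $n$, $c_0$ and $C$.*

Put $k=n-8$, and take $\varepsilon$ from Theorem D for $(\mathbb{HP}^2,\mathbb{HP}^1,k)$.

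**Step 1.** *There is a smooth path of metrics $\hat h_s$, $0\le s\le1$, on $S^n$ with positive conformal classes, such that $\hat h_0$ is round, every $\hat h_s$ equals $\hat h_0$ on a fixed ball, and $[\hat h_1]$ contains an $\varepsilon$-copy of $(\mathbb{HP}^2,\mathbb{HP}^1,k)$.*

Fix $t_1<1$ close to $1$. If $k=0$, take
$$\hat h_s=g_{S^8}-st_1\chi\sum_\alpha\eta_\alpha^2,$$
where the cutoff $\chi$ vanishes within distance $\sigma$ of the pole $\theta=\pi$ and equals $1$ beyond distance $2\sigma$. The tensors $\eta_\alpha^2$ vanish to second order at the pole. So as $\sigma\to0$, the difference $\hat h_s-g_{st_1}$ is bounded in $C^2$, tends to zero in $C^0$, and has shrinking support. Positivity follows from (6.1) and (S).

If $k\ge1$, let $H^k$ denote hyperbolic $k$-space, with $H^1=\mathbb R$. We use the conformal equivalence of $S^n\setminus S^{k-1}$ with $S^8\times H^k$:
$$g_{S^n}=\cos^2\alpha\,g_{S^8}+d\alpha^2+\sin^2\alpha\,g_{S^{k-1}}=\cos^2\alpha\,(g_{S^8}+g_{H^k}).$$
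Fix a small $\rho>0$, and put $\gamma_\tau=\rho^{2\tau}g_{\tau t_1}$ for $0\le\tau\le1$. By (6.1), these metrics have scalar curvature at least $56$.

Choose a compactly supported function $\chi:H^k\to[0,1]$, equal to $1$ on a unit ball, with $|\nabla\chi|+|\nabla^2\chi|\le\sigma$. A slowly varying radial function will do. On $S^8\times H^k$ define
$$\tilde h_s=\gamma_{s\chi(a)}+g_{H^k},\qquad a\in H^k .$$
Then $\hat h_s=\cos^2\alpha\,\tilde h_s$ extends smoothly to $S^n$ and is round near $S^{k-1}$. Over the unit ball, $\rho^{-2}\tilde h_1=g_{t_1}+\rho^{-2}g_{H^k}$. This contains an $\varepsilon$-copy when $t_1$ is close to $1$ and $\rho$ is small.

With $t_1$ and $\rho$ fixed, let $\sigma\to0$. The scalar curvature of $\tilde h_s$ is at least $56-k(k-1)-O(\sigma)$. Its volume form is $e^{2w}$ times that of $\tilde h_0$, with $|\nabla_aw|=O(\sigma)$. Apply the bound $-\Delta_{H^k}\ge(k-1)^2/4$ to $e^w\phi$ on each slice $\{\mathrm{pt}\}\times H^k$. For compactly supported $\phi$ this gives
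$$\mathcal E_{\tilde h_s}(\phi)\ge\Big(\frac{(k-1)^2}4+\frac{n-2}{4(n-1)}\big(56-k(k-1)\big)-O(\sigma)\Big)\int\phi^2=\Big(\frac{49}4-O(\sigma)\Big)\int\phi^2 .$$

By conformal covariance and $\cos\alpha\le1$, we get $\mathcal E_{\hat h_s}(\phi)\ge\int\phi^2\,dv_{\hat h_s}$ for $\phi\in C_c^\infty(S^n\setminus S^{k-1})$ when $\sigma$ is small. These functions are dense in $H^1(S^n)$, so $[\hat h_s]$ is positive.

**Step 2.** We insert this path into $M$, following Kobayashi's connected sum argument [K].

Stereographic projection from the fixed ball, followed by a dilation, turns $[\hat h_s]$ into the classes of metrics $e+\beta_s$ on $\mathbb R^n$. Here $e$ is Euclidean, $\beta_0=0$, and $\beta_s$ is supported in the unit ball. By conformal invariance and compactness of the path, there is $c_0>0$ with
$$\mathcal E_{e+\beta_s}(\phi)\ge c_0\|\phi\|_{2^*}^2$$
for all $s$ and all compactly supported $\phi$.

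Choose $h\in c$ and normal coordinates $x$ about a point of $B$. For small $\delta$, define
$$h_s=h+(\beta_s)_{jl}(x/\delta)\,dx^jdx^l .$$
Then $h_0=h$, and $h_s=h$ outside $B$. After rescaling by $\delta^{-1}$, the metric $h_1$ converges locally smoothly to $e+\beta_1$ as $\delta\to0$. So $c'=[h_1]$ contains an $\varepsilon$-copy inside $B$. The same holds for every class $C^2$-close to $c'$ on $B$, and all these classes are unfillable.

Finally, suppose that $c$ is positive. On $\{|x|\le\sqrt\delta\}$, the rescaled metric $h_s$ differs from $e+\beta_s$ by $O(\delta)$ in $C^0$. The scalar curvatures differ by $O(\delta^2)$ on a ball of radius $\delta^{-1/2}$, hence by $O(\delta)$ in $L^{n/2}$. By (S),
$$\mathcal E_{h_s}(\phi)\ge\tfrac{c_0}2\|\phi\|_{2^*}^2$$
for $\phi$ supported in $\{|x|\le\sqrt\delta\}$.

Let $\vartheta$ equal $0$ on $\{|x|\le\delta\}$, equal $\pi/2$ outside $\{|x|\le\sqrt\delta\}$, and be affine in $\log|x|$ in between. Then $\|\nabla\vartheta\|_{L^n}\to0$ as $\delta\to0$. For every $\phi\in H^1(M)$,
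$$\mathcal E_{h_s}(\phi)=\mathcal E_{h_s}(\phi\cos\vartheta)+\mathcal E_h(\phi\sin\vartheta)-\int|\nabla\vartheta|^2\phi^2\ge\big(c_1-\|\nabla\vartheta\|_{L^n}^2\big)\|\phi\|_{2^*}^2,$$
where $c_1>0$ is independent of $s$ and $\delta$. So for small $\delta$, every class $[h_s]$ is positive. ∎
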